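\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}

\begin{document}

\title{Limits of the Fourier--Galerkin Method with Spherical Truncation\\ are Suitable Weak Solutions of the Navier--Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Fourier--Galerkin method for the three dimensional Navier--Stokes equations. Limits of finite element approximations are known to satisfy the local energy inequality, that is, to be \emph{suitable}. The proof tests the scheme with a weight times the discrete solution and removes the remainder by super-approximation. Trigonometric polynomials have no super-approximation property, and the same question for Fourier approximations has remained open. We show that the property does hold along the Galerkin solutions. Consequently every limit of the unmodified method is suitable, for all data of finite energy, on the torus and on the whole space. The result covers the classical construction with Stokes eigenfunctions on the torus and, more generally, truncation to any symmetric convex body without flat faces. For truncation to a cube we obtain a conditional result.
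\end{abstract}

\section{Introduction}
Let $\Omega$ be the torus $\T^3=(\R/2\pi\Z)^3$ or the space $\R^3$, and let $\nu,T>0$. We consider the Navier--Stokes equations
\begin{equation}\label{NS}
\begin{split}
\partial_tu-\nu\Delta u+\nabla\cdot(u\otimes u)+\nabla p&=f\quad\text{in }(0,T)\times\Omega,\\
\nabla\cdot u=0,\qquad u(0)&=u_0,
\end{split}
\end{equation}
where $u_0\in L^2(\Omega)$ and $f\in L^2(0,T;H^{-1}(\Omega))$ are divergence free. A weak solution is called suitable if it satisfies the local energy inequality
\begin{equation}\label{LEI0}
\partial_t\frac{|u|^2}{2}+\nabla\cdot\Big(\Big(\frac{|u|^2}{2}+p\Big)u\Big)-\nu\Delta\frac{|u|^2}{2}+\nu|\nabla u|^2\le f\cdot u .
\end{equation}

Weak solutions were constructed by Leray \cite{Leray} by regularization and by Hopf \cite{Hopf} by the Galerkin method. The inequality \eqref{LEI0} is the hypothesis of the partial regularity theory of Scheffer \cite{Scheffer} and of Caffarelli, Kohn and Nirenberg \cite{CKN}. It is preserved by several regularizations of the equations; see \cite{CKN,BdV,BCI}. For numerical methods, Guermond \cite{G06,G07} proved that finite element limits are suitable, and this was extended to fully discrete schemes in \cite{BFS}. These works rest on the super-approximation, or discrete commutator, property of finite element spaces \cite{NiSc,Bertoluzza}.

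However, that property fails for trigonometric polynomials. Whether the Fourier--Galerkin method produces suitable solutions is recorded as an open problem in \cite{G06,BCI,BS}. This method is both the textbook existence proof on the torus \cite{RRS} and the basis of dealiased spectral simulations of turbulence. Biryuk, Craig and Ibrahim \cite{BCI} obtained suitability under an additional hypothesis on the approximations. The unconditional results change the scheme, by adding a spectral hyperviscosity \cite{GP} or a Voigt term \cite{BS}. We are not aware of any unconditional result for the method itself.

Our starting point is the energy argument of Chen, Singler and Zhang \cite{CSZ} for convection dominated problems, which follows \cite{AM,FQZ} and parallels \cite{G06}. One tests with a weight times the discrete solution, splits this function into its projection and a remainder, and shows that the remainder is negligible. In those works the remainder is small for every discrete function. For Fourier spaces it is not, but it only involves the modes within a bounded distance of the cutoff $N$. We prove that the \emph{equation} keeps these modes small. For truncation to the ball $|\xi|\le N$, the Galerkin solution $u_N$ satisfies
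\begin{equation}\label{intro}
\int_0^T\sum_{N-m<|\xi|\le N}|\xi|^2|\widehat u_N(\xi,t)|^2\,dt\le CmN^{-1/2}+o(1),
\end{equation}
where the last term comes from the linear Stokes problem. The reason is that the part of $u_N\otimes u_N$ that drives the high modes is of size $N^{-1}$ in $L^2(0,T;L^1)$, and an integrable source cannot distinguish neighboring spherical shells. Thus the outermost shell dissipates about as much energy as each of many shells below it, while the total dissipation is bounded. The comparison of shells is a $TT^*$ argument of the kind used in Fourier restriction theory \cite{Tomas}.

We prove \eqref{intro} in Section \ref{sec:stab}. In Section \ref{sec:conv} we deduce that every Galerkin limit is suitable whenever the truncation region has no flat face. If there are flat faces, as for the cube $|\xi|_\infty\le N$, we fall short of this. In that case we prove suitability unless the approximations dissipate a fixed amount of energy in a vanishing time.

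\section{Suitable solutions and Galerkin formulation}
We first fix notation. We write $\|\cdot\|$ for the norm of $L^2(\Omega)$, and $\langle\cdot,\cdot\rangle$ for the pairing of $H^{-1}$ with $H^1$. Let $\lambda$ be the counting measure on $\Z^3$ if $\Omega=\T^3$, and Lebesgue measure on $\R^3$ if $\Omega=\R^3$. In both cases
\[
\widehat v(\xi)=(2\pi)^{-3/2}\int_\Omega v(x)e^{-i\xi\cdot x}\,dx,\qquad \|v\|^2=\int|\widehat v|^2\,d\lambda .
\]
The spectrum of $v$ is the support of $\widehat v$. The Leray projection $\PP$ has the symbol $\PP(\xi)=I-\xi\otimes\xi/|\xi|^2$, with $\PP(0)=I$.

\subsection{Suitable weak solutions}
For a weight $\phi=\phi(t,x)$ with $\phi(T)=0$, set
\begin{align*}
\mathcal L(u_0,u,p;\phi)&=\int_\Omega\frac{|u_0|^2}{2}\phi(0)+\int_0^T\langle f,\phi u\rangle\\
&\quad+\int_0^T\!\!\int_\Omega\Big[\frac{|u|^2}{2}(\partial_t\phi+\nu\Delta\phi)+\Big(\frac{|u|^2}{2}+p\Big)u\cdot\nabla\phi\Big].
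\end{align*}

\begin{definition}
A distributional solution $(u,p)$ of \eqref{NS} with $u\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$ and $p\in L^{3/2}((0,T)\times\Omega)$ is \emph{suitable} if
\begin{equation}\label{LEI}
\nu\int_0^T\!\!\int_\Omega\phi|\nabla u|^2\le\mathcal L(u_0,u,p;\phi)\qquad\text{for all }0\le\phi\in C_c^\infty([0,T)\times\Omega).
\end{equation}
\end{definition}

\subsection{The Galerkin formulation}
Let $\K=-\K\subset\R^3$ be a compact convex set with nonempty interior, and let $\rho$ be the norm whose unit ball is $\K$. Let $\Pi_R$ be the Fourier projection onto $\{\rho\le R\}$. Let $X_R$ be the space of real, divergence free $L^2$ fields with spectrum in $\{\rho\le R\}$. We consider a sequence of closed subspaces $V_N$, indexed by real numbers $N\to\infty$ (repetitions are allowed), with the following property.
\begin{description}
\item[(A1)] $X_{N-1}\subset V_N\subset X_N$ and $\Delta V_N\subset V_N$.
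\end{description}
The basic example is $V_N=X_N$. On the torus we may also take the span of the first $n$ Stokes eigenfunctions, ordered by eigenvalue, with any choice of basis in each eigenspace. Then $\K$ is the Euclidean ball and $N^2$ is the $n$th eigenvalue. Here the constants count as eigenfunctions; they do not affect the solution if the data have mean zero.

Let $P_N$ be the $L^2$-projection onto $V_N$. By (A1) it commutes with $\Delta$, so $\|\nabla P_Nv\|\le\|\nabla v\|$. The Galerkin method is to find $u_N:[0,T]\to V_N$ such that
\begin{equation}\label{Gal}
\partial_tu_N-\nu\Delta u_N+P_N\nabla\cdot(u_N\otimes u_N)=P_Nf,\qquad u_N(0)=P_Nu_0 .
\end{equation}
We define $p_N=(-\Delta)^{-1}\nabla\cdot\nabla\cdot(u_N\otimes u_N)$. Throughout, $C$ and $c$ are positive constants that depend only on $\nu$, $T$, $\K$, $\|u_0\|$ and $\|f\|_{L^2(0,T;H^{-1})}$, and $N$ is taken large enough.

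We recall the classical compactness result; see, e.g., \cite{RRS,BCD}.

\begin{lemma}\label{classical}
Problem \eqref{Gal} has a unique solution, and
\begin{equation}\label{energy}
\sup_{0\le t\le T}\|u_N(t)\|^2+\int_0^T\|\nabla u_N\|^2\,dt\le C .
\end{equation}
The sequence $u_N$ is bounded in $L^3((0,T)\times\Omega)$. Along a subsequence, $u_N\to u$ weakly in $L^2(0,T;H^1)$ and strongly in $L^3_{\rm loc}([0,T]\times\Omega)$, and $p_N\to p$ weakly in $L^{3/2}((0,T)\times\Omega)$. The pair $(u,p)$ solves \eqref{NS} in the sense of distributions.
\end{lemma}

The usual proof applies under (A1). Testing with $u_N$ gives \eqref{energy}, and hence a bound in $L^2\cap L^{10/3}$. Since $P_N$ is a contraction of $H^1$, the derivative $\partial_tu_N$ is bounded in $L^{4/3}(0,T;H^{-1})$. The Aubin--Lions lemma and the Calder\'on--Zygmund theorem give the rest. We call any pair $(u,p)$ obtained in this way a \emph{Galerkin limit}.

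\subsection{A weighted energy identity}
For an integer $m\ge1$, a \emph{weight of degree $m$} is a real smooth function $\phi$ on $[0,T]\times\Omega$ with the following properties: $\phi$ and all its derivatives are bounded, $\phi(T)=0$, and each $\phi(t)$ has spectrum in $\{\rho\le m\}$. Let $R_N=\PP-P_N$. This is an orthogonal projection.

\begin{lemma}\label{identity}
For every such weight,
\begin{equation}\label{LEN}
\nu\int_0^T\!\!\int_\Omega\phi|\nabla u_N|^2=\mathcal L(P_Nu_0,u_N,p_N;\phi)+\D_N(\phi),
\end{equation}
where
\begin{equation}\label{defD}
\D_N(\phi)=\int_0^T\big\langle\nabla\cdot(u_N\otimes u_N)-f,\,R_N(\phi u_N)\big\rangle\,dt .
\end{equation}
\end{lemma}
\begin{proof}
We have $\nabla\cdot(u_N\otimes u_N)+\nabla p_N=\PP\nabla\cdot(u_N\otimes u_N)$ and $f=\PP f$. Therefore \eqref{Gal} reads
\[
\partial_tu_N-\nu\Delta u_N+\nabla\cdot(u_N\otimes u_N)+\nabla p_N-f=R_N\big(\nabla\cdot(u_N\otimes u_N)-f\big).
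\]
Test with $\phi u_N$ and integrate by parts.
\end{proof}

\begin{remark}
In a finite element space, the part of $\phi v_h$ that leaves the space is smaller than $v_h$ by a factor $h$. Nothing of the kind holds here. On the torus, let $\K$ be the ball, $N$ an integer and $V_N=X_N$. For $v=\cos(Nx_1)e_2$ and $\phi=2+2\cos x_1$ we get $R_N(\phi v)=\cos((N+1)x_1)e_2$, which has the same norm as $v$.
\end{remark}

\section{Stability near the cutoff}\label{sec:stab}
The aim of this section is to bound
\begin{equation}\label{defdelta}
\delta_N(m)=\int_0^T\|\nabla(I-\Pi_{N-m})u_N\|^2\,dt ,
\end{equation}
the dissipation in the outer layer of thickness $m$. We need a geometric condition on the truncation.
\begin{description}
\item[(A2)] $\K$ has no flat face: every supporting plane meets $\K$ in a point or a segment.
\end{description}
Balls, ellipsoids and the unit balls of $\ell^q$ with $1<q<\infty$ satisfy (A2). The cube does not.

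\subsection{Preliminary material}
Let $\sigma$ be the measure on $\partial\K$ for which $d\xi=r^2\,dr\,d\sigma(\theta)$ in the coordinates $\xi=r\theta$, $r=\rho(\xi)$. It has a bounded density with respect to surface measure. These coordinates, and on the torus a covering of the lattice points by unit cubes, give
\begin{equation}\label{count}
\lambda\{R\le\rho\le R+m\}\le CmN^2\qquad\text{if }m\ge1,\ R+m\le2N .
\end{equation}

The first lemma isolates the part of the nonlinearity that reaches the cutoff.

\begin{lemma}\label{source}
There is a real matrix field $F_N$ such that $\widehat F_N=\widehat{u_N\otimes u_N}$ on $\{\rho>N/2\}$ and
\begin{equation}\label{FL1}
\int_0^T\|F_N\|_{L^1(\Omega)}^2\,dt\le CN^{-2}.
\end{equation}
\end{lemma}
\begin{proof}
Write $u_N=v+w$ with $v=\Pi_{N/4}u_N$. The spectrum of $v\otimes v$ lies in $\{\rho\le N/2\}$. Set
\[
F_N=u_N\otimes u_N-v\otimes v=w\otimes u_N+v\otimes w .
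\]
Then $\|F_N\|_{L^1}\le2\|u_N\|\|w\|\le CN^{-1}\|u_N\|\|\nabla u_N\|$, and \eqref{energy} gives \eqref{FL1}.
\end{proof}

Next we write the dissipation produced by a source as a quadratic form. For a $3\times3$ matrix $A$ and $\tau\ge0$, let
\[
b(\xi)A=\PP(\xi)A\xi,\qquad M_\tau(\xi)=e^{-\nu\tau|\xi|^2}\,b(\xi)^*b(\xi).
\]
The symbol $b^*b$ is smooth away from the origin and homogeneous of degree two. Hence
\begin{equation}\label{Mbound}
|M_\tau(\xi)|+N|\nabla M_\tau(\xi)|\le CN^2e^{-cN^2\tau}\qquad\text{for }N/2\le\rho(\xi)\le2N .
\end{equation}
Given a matrix field $G$ on $(0,T)\times\Omega$, extended by zero for $t>T$, let $Z[G]$ solve
\[
\partial_tZ-\nu\Delta Z=-\PP\nabla\cdot G\quad\text{for }t>0,\qquad Z(0)=0 .
\]

\begin{lemma}\label{duhamel}
For $\xi\ne0$,
\begin{equation}\label{quad}
\nu|\xi|^2\int_0^\infty|\widehat{Z[G]}(\xi,t)|^2\,dt=\frac12\int_0^T\!\!\int_0^TM_{|s-s'|}(\xi)\widehat G(\xi,s):\overline{\widehat G(\xi,s')}\,ds\,ds' .
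\end{equation}
\end{lemma}
\begin{proof}
We have $\widehat{Z[G]}(\xi,t)=-i\int_0^te^{-\nu|\xi|^2(t-s)}b(\xi)\widehat G(\xi,s)\,ds$. Expand the square and use
\[
\nu|\xi|^2\int_{\max(s,s')}^\infty e^{-\nu|\xi|^2(2t-s-s')}\,dt=\tfrac12e^{-\nu|\xi|^2|s-s'|}.\qedhere
\]
\end{proof}

Assumption (A2) enters only through the following lemma of Riemann--Lebesgue type. It is probably known, and we include the short proof.

\begin{lemma}\label{RL}
If (A2) holds and $a\in L^1(\sigma)$, then $\int_{\partial\K}a(\theta)e^{i\theta\cdot z}\,d\sigma(\theta)\to0$ as $|z|\to\infty$.
\end{lemma}
\begin{proof}
By a partition of unity we may work in a chart in which $\partial\K$ is a Lipschitz graph $y\mapsto\theta(y)$, $y\in\R^2$. The integral becomes $I(z)=\int A(y)e^{iz\cdot\theta(y)}dy$, where $A\in L^1$ has compact support in the chart. It suffices to consider sequences $z_n$ with $|z_n|\to\infty$ and $z_n/|z_n|\to e$.

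Let $g=\nabla_y(e\cdot\theta)$ and fix $h\in\R^2$. At each point of differentiability of $\theta$,
\[
z_n\cdot\big(\theta(y+h/|z_n|)-\theta(y)\big)\to h\cdot g(y).
\]
Replace $y$ by $y+h/|z_n|$ in the integral. Continuity of translations in $L^1$ and dominated convergence give
\[
I(z_n)=\int A(y)e^{iz_n\cdot\theta(y)}e^{ih\cdot g(y)}\,dy+o(1).
\]
Averaging over $h\in[-H,H]^2$, we obtain
\[
\limsup_{n\to\infty}|I(z_n)|\le\int|A(y)|\,\Big|\frac1{4H^2}\int_{[-H,H]^2}e^{ih\cdot g(y)}\,dh\Big|\,dy .
\]
If $g(y)=0$, then $\theta(y)$ lies in one of the two supporting planes orthogonal to $e$. By (A2) this happens only on a null set. Hence the right side tends to zero as $H\to\infty$.
\end{proof}

We apply the lemma to a specific family of amplitudes. Let $\kappa=\frac12\min_{\partial\K}|\theta|^2$ and
\[
a_{l,s}(\theta)=\theta_l\,e^{-s(|\theta|^2-\kappa)}\,b(\theta)^*b(\theta),\qquad l=1,2,3,\quad s\ge0 .
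\]
Define
\begin{equation}\label{defeps}
\omega(t)=\sup_{l,\,s,\,|z|\ge t}\Big|\int_{\partial\K}a_{l,s}(\theta)e^{i\theta\cdot z}\,d\sigma(\theta)\Big|,\qquad
\varepsilon_N=\frac1N+\sup_{t>0}\frac{t\,\omega(Nt/2)}{1+t^2}.
\end{equation}
The amplitudes are uniformly bounded and uniformly Lipschitz, so they form a relatively compact subset of $C(\partial\K)$. Under (A2), Lemma \ref{RL} therefore gives $\omega(t)\to0$ as $t\to\infty$. Treating $t\le N^{-1/2}$ and $t>N^{-1/2}$ separately, we conclude that
\begin{equation}\label{epszero}
\varepsilon_N\to0\quad\text{under (A2)}.
\end{equation}
If $\K$ is the Euclidean ball, then $a_{l,s}=e^{-s/2}a_{l,0}$. The Fourier transform of a smooth density on the sphere is $O(|z|^{-1})$ \cite[Chapter VIII]{Stein}. Thus $\omega(t)\le C/t$, and
\begin{equation}\label{epsball}
\varepsilon_N\le C/N\quad\text{for the ball}.
\end{equation}

Finally, we introduce smooth shells. Fix $0\le\chi\in C_c^\infty(\R^3)$ with support in $\K$ and integral one, and set
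\[
S_R=\{R<\rho\le R+1\},\qquad W_R=\chi*1_{S_R},\qquad K_R(x,\tau)=\int W_R(\xi)M_\tau(\xi)e^{i\xi\cdot x}\,d\lambda(\xi).
\]
The function $W_R$ is supported in $\{R-1\le\rho\le R+2\}$. By \eqref{count} and \eqref{Mbound}, $|K_R|\le CN^4e^{-cN^2\tau}$ for $R$ near $N$. The next lemma shows that the difference of two nearby kernels is of lower order, uniformly in $x$.

\begin{lemma}\label{kernel}
For $R,R'\in[7N/8,N]$ and $\tau\ge0$,
\[
\sup_{x\in\Omega}|K_R(x,\tau)-K_{R'}(x,\tau)|\le C\,(1+|R-R'|)\,\varepsilon_N\,N^4e^{-cN^2\tau}.
\]
\end{lemma}
\begin{proof}
Let $k_R=\chi*(1_{S_R}M_\tau)\in C_c^\infty(\R^3)$. By \eqref{Mbound}, $|k_R-W_RM_\tau|\le CNe^{-cN^2\tau}$. By \eqref{count}, this difference is supported in a set of $\lambda$-measure at most $CN^2$. So replacing $W_RM_\tau$ by $k_R$ changes $K_R$ by at most $CN^3e^{-cN^2\tau}$. This is admissible because $\varepsilon_N\ge1/N$.

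Write $\widetilde k(z)=\int_{\R^3}k(\xi)e^{i\xi\cdot z}d\xi$. On the torus, Poisson summation gives
\begin{equation}\label{poisson}
\int k_R(\xi)e^{i\xi\cdot x}\,d\lambda(\xi)=\sum_{n\in\Z^3}\widetilde k_R(x+2\pi n).
\end{equation}
On $\R^3$ the same formula holds with only the term $n=0$. In polar coordinates,
\[
\widetilde k_R(z)=\widetilde\chi(z)\int_R^{R+1}J(r,z)\,dr,\qquad J(r,z)=r^2\int_{\partial\K}M_\tau(r\theta)e^{ir\theta\cdot z}\,d\sigma(\theta).
\]
We estimate $\partial_rJ$ for $7N/8\le r\le N+1$. The terms in which the derivative falls on $r^2M_\tau(r\theta)$ are at most $CN^3e^{-cN^2\tau}$, by \eqref{Mbound}. With $s=\nu\tau r^2$, the remaining term equals
\[
i\,r^4e^{-\kappa s}\sum_{l=1}^3z_l\int_{\partial\K}a_{l,s}(\theta)e^{i\theta\cdot(rz)}\,d\sigma(\theta).
\]
Since $|rz|\ge N|z|/2$, the definition \eqref{defeps} gives
\[
|\partial_rJ(r,z)|\le CN^4e^{-cN^2\tau}\big(N^{-1}+|z|\,\omega(N|z|/2)\big)\le C\varepsilon_NN^4e^{-cN^2\tau}(1+|z|^2).
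\]
Moreover $|\widetilde\chi(z)|\le C(1+|z|)^{-6}$. Hence
\[
|\widetilde k_R(z)-\widetilde k_{R'}(z)|\le C|R-R'|\,\varepsilon_NN^4e^{-cN^2\tau}(1+|z|)^{-4}.
\]
Summing over $n$ in \eqref{poisson} completes the proof.
\end{proof}

\subsection{Proof of the stability estimate}
Let $Y$ solve the linear problem $\partial_tY-\nu\Delta Y=f$, $Y(0)=u_0$. It does not depend on $N$, and it satisfies the bound \eqref{energy}. In particular,
\begin{equation}\label{tail}
\eta_N:=\int_0^T\|\nabla(I-\Pi_{N/2})Y\|^2\,dt\to0\qquad\text{as }N\to\infty .
\end{equation}
Let $Z=Z[u_N\otimes u_N]$. No truncation is applied in the equations for $Y$ and $Z$. Since $P_N$ commutes with $\Delta$, we have
\begin{equation}\label{rep}
u_N=P_N(Y+Z)\quad\text{on }[0,T].
\end{equation}
For $1\le m\le N/4$, assumption (A1) gives $(I-\Pi_{N-m})u_N=P_N(\Pi_N-\Pi_{N-m})(Y+Z)$. Therefore
\begin{equation}\label{split}
\delta_N(m)\le2\eta_N+2\int_0^\infty\|\nabla(\Pi_N-\Pi_{N-m})Z\|^2\,dt .
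\end{equation}

\begin{theorem}[Stability near the cutoff]\label{stab}
If (A1) holds, then for all integers $1\le m\le N/4$,
\begin{equation}\label{stabest}
\delta_N(m)\le Cm\,\varepsilon_N^{1/2}+2\eta_N .
\end{equation}
If (A2) also holds, then $\delta_N(m)\to0$ for every fixed $m$.
\end{theorem}
\begin{proof}
Let $L=\lceil\varepsilon_N^{-1/2}\rceil$. Since $1/N\le\varepsilon_N\le C$, we have $L\le C\varepsilon_N^{-1/2}$ and $L+2\le N/8$. If $m>L$, then \eqref{stabest} follows from \eqref{energy}. So let $m\le L$, and define
\[
E_j=\nu\int_0^\infty\!\!\int W_{N-j}(\xi)\,|\xi|^2|\widehat Z(\xi,t)|^2\,d\lambda(\xi)\,dt,\qquad j=0,1,\dots,L+2 .
\]
We proceed in three steps.

\textbf{Step 1: the inner shells have bounded total dissipation.} By \eqref{rep} and (A1), $\Pi_{N-1}Z=\Pi_{N-1}(u_N-Y)$ on $[0,T]$. For $t>T$ the field $Z$ solves the homogeneous heat equation. Hence
\[
\nu\int_0^\infty\|\nabla\Pi_{N-1}Z\|^2\,dt\le\nu\int_0^T\|\nabla(u_N-Y)\|^2\,dt+\frac12\|u_N(T)-Y(T)\|^2\le C .
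\]
For $j\ge3$ the function $W_{N-j}$ is supported in $\{\rho\le N-1\}$, and $\sum_jW_{N-j}\le1$. Thus $\sum_{j=3}^{L+2}E_j\le C$. So there is an index $j_*\in\{3,\dots,L+2\}$ with
\begin{equation}\label{pigeon}
E_{j_*}\le C/L .
\end{equation}

\textbf{Step 2: nearby shells dissipate nearly the same energy.} All the $W_{N-j}$ are supported in $\{\rho>N/2\}$. There we may replace $u_N\otimes u_N$ by the field $F_N$ of Lemma \ref{source}. Integrating \eqref{quad} against $W_{N-j}\,d\lambda$ gives
\[
E_j=\frac1{2(2\pi)^3}\int_0^T\!\!\int_0^T\!\!\int_\Omega\!\int_\Omega K_{N-j}(y-x,|s-s'|)\,F_N(s,x):F_N(s',y)\,dx\,dy\,ds\,ds' .
\]
Therefore, for $0\le j\le L+2$,
\begin{align*}
|E_j-E_{j_*}|&\le CL\varepsilon_NN^4\int_0^T\!\!\int_0^Te^{-cN^2|s-s'|}\|F_N(s)\|_{L^1}\|F_N(s')\|_{L^1}\,ds\,ds'&&\text{by Lemma \ref{kernel}},\\
&\le CL\varepsilon_NN^2\int_0^T\|F_N(s)\|_{L^1}^2\,ds&&\text{by Young's inequality},\\
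&\le CL\varepsilon_N&&\text{by \eqref{FL1}}.
\end{align*}

\textbf{Step 3: the outer layer.} By \eqref{pigeon} and Step 2,
\[
E_j\le C(L^{-1}+L\varepsilon_N)\le C\varepsilon_N^{1/2}\qquad\text{for }0\le j\le L+2 .
\]
The shells $S_N,S_{N-1},\dots,S_{N-m-1}$ partition $\{N-m-1<\rho\le N+1\}$. Hence $\sum_{j=0}^{m+1}W_{N-j}=1$ on $\{N-m<\rho\le N\}$, and
\[
\nu\int_0^\infty\|\nabla(\Pi_N-\Pi_{N-m})Z\|^2\,dt\le\sum_{j=0}^{m+1}E_j\le Cm\,\varepsilon_N^{1/2}.
\]
With \eqref{split}, this proves \eqref{stabest}. The last assertion follows from \eqref{epszero} and \eqref{tail}.
\end{proof}

\begin{remark}
For the ball, \eqref{stabest} and \eqref{epsball} give \eqref{intro}. The powers of $N$ in Step 2 balance exactly: a shell contains about $N^2$ modes, and \eqref{FL1} supplies $N^{-2}$. Estimating each shell on its own would give only $E_j\le C$. The gain comes entirely from comparing shells.
\end{remark}

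\section{Convergence analysis}\label{sec:conv}

\subsection{Assumptions and main result}
We assume nothing about the data beyond what was stated after \eqref{NS}, and nothing about the regularity of the solution. The main result is the following.

\begin{theorem}\label{main}
If (A1) and (A2) hold, then every Galerkin limit is a suitable weak solution of \eqref{NS}. Moreover, for every weight $\phi$ of degree $m\le N/8$, the error in the local energy identity \eqref{LEN} satisfies
\begin{equation}\label{rate}
|\D_N(\phi)|\le C\|\phi\|_{L^\infty}\big(m\,\varepsilon_N^{1/4}+m^{1/2}\eta_N^{1/2}\big),
\end{equation}
where $\varepsilon_N\to0$ and $\eta_N\to0$.
\end{theorem}

For the Euclidean ball we obtain the classical constructions.

\begin{corollary}\label{cor}
Let $u_N$ be the Galerkin approximations on $\T^3$ built from the first $n$ Stokes eigenfunctions, or the Friedrichs approximations on $\R^3$ with cutoff $|\xi|\le N$.
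\begin{enumerate}
\item[(i)] Every limit is suitable.
\item[(ii)] If $u_0\in H^{1/4}$ and $f\in L^2(0,T;H^{-3/4})$, then $|\D_N(\phi)|\le C'mN^{-1/4}\|\phi\|_{L^\infty}$ for weights of degree $m\le N/8$. The constant $C'$ also depends on these norms of the data.
\item[(iii)] If $f=0$, then for every limit, the set of points of $(0,T)\times\Omega$ near which $u$ is not essentially bounded has zero one dimensional parabolic Hausdorff measure.
\end{enumerate}
\end{corollary}

Part (i) is a special case of Theorem \ref{main}. In part (ii) we have $Y\in L^2(0,T;H^{5/4})$, so $\eta_N\le C'N^{-1/2}$, and we use \eqref{rate} and \eqref{epsball}. Part (iii) is the theorem of \cite{CKN} for suitable weak solutions; see \cite{Lin} for the version with $p\in L^{3/2}$.

Without (A2) we can prove less. By \eqref{energy}, the measures $\mu_N=\|\nabla u_N(t)\|^2dt$ on $[0,T]$ are bounded. After passing to a further subsequence, they converge weakly to a measure $\mu$.

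\begin{theorem}\label{flat}
Let (A1) hold, with $\K$ arbitrary; for instance, $\K$ may be a cube. If $\mu$ has no atoms, then the corresponding Galerkin limit is suitable.
\end{theorem}

\begin{remark}
For $f=0$ we have $2\nu\mu_N([s,t])=\|u_N(s)\|^2-\|u_N(t)\|^2$. So a limit can fail to be suitable only if the approximations lose a fixed amount of energy over time intervals whose length tends to zero. Theorem \ref{flat} does not require strong convergence of $\nabla u_N$, and it allows $\mu$ to be singular.
\end{remark}

\subsection{Proof of Theorems \ref{main} and \ref{flat}}
The proof has three steps. The first two do not use (A2).

\subsubsection{Step 1: super-approximation along the solution}

\begin{lemma}\label{super}
Let $\phi$ be a weight of degree $m\le N/8$. Then
\begin{align}
\int_0^T\|R_N(\phi u_N)\|_{H^1}^2\,dt&\le C\|\phi\|_{L^\infty}^2\,\delta_N(m+1),\label{super1}\\
|\D_N(\phi)|&\le Cm^{1/2}\|\phi\|_{L^\infty}\,\delta_N(m+1)^{1/2}.\label{super2}
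\end{align}
\end{lemma}
\begin{proof}
Let $w=R_N(\phi u_N)$ and $v=(I-\Pi_{N-m-1})u_N$. The product $\phi\,(u_N-v)$ has spectrum in $\{\rho\le N-1\}$. Its Leray projection therefore belongs to $X_{N-1}\subset V_N$, so $w=R_N(\phi v)$.

The field $w$ is divergence free and orthogonal to $X_{N-1}$, and $\phi u_N$ has spectrum in $\{\rho\le N+m\}$. Hence $\widehat w$ vanishes outside $A=\{N-1<\rho\le N+m\}$. It follows that
\[
\|w\|_{H^1}\le CN\|w\|\le CN\|\phi\|_{L^\infty}\|v\|\le C\|\phi\|_{L^\infty}\|\nabla v\| ,
\]
which gives \eqref{super1}.

On $A$ we may replace $u_N\otimes u_N$ by $F_N$. By \eqref{count},
\[
|\langle\nabla\cdot(u_N\otimes u_N),w\rangle|\le\Big(\int_A|\widehat F_N|^2\,d\lambda\Big)^{1/2}\|\nabla w\|\le Cm^{1/2}N\|F_N\|_{L^1}\|\nabla w\| .
\]
Also $|\langle f,w\rangle|\le\|f\|_{H^{-1}}\|w\|_{H^1}$. Insert these bounds into \eqref{defD} and apply the Cauchy--Schwarz inequality in time. Then \eqref{FL1} and \eqref{super1} give \eqref{super2}.
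\end{proof}

\subsubsection{Step 2: passage to the limit}

\begin{lemma}\label{limit}
Suppose that $\delta_N(m)\to0$ for every fixed $m$, along a subsequence as in Lemma \ref{classical}. Then the limit $(u,p)$ is suitable.
\end{lemma}
\begin{proof}
Let $0\le\phi\in C_c^\infty([0,T)\times\Omega)$. Choose a Schwartz function $\zeta\ge0$ on $\R^3$ with integral one and Fourier transform supported in $\K$. For example, take a multiple of $|\widetilde g|^2$, with $g\ne0$ smooth and supported in $\K/2$. Set
\[
\phi_m(t,x)=\int_{\R^3}\zeta(y)\,\phi(t,x-y/m)\,dy .
\]
Then $\phi_m$ is a nonnegative weight of degree $m$. If $\Omega=\R^3$, it decays rapidly in $x$, together with its derivatives.

Fix $m$ and let $N\to\infty$ in \eqref{LEN} with the weight $\phi_m$. By Lemma \ref{super}, $\D_N(\phi_m)\to0$. We have $P_Nu_0\to u_0$ in $L^2$. The terms that are quadratic or cubic in $u_N$ converge, by the local strong convergence in $L^3$, the global bounds in $L^2\cap L^3$, and the decay of $\phi_m$. For the same reasons $u_N\cdot\nabla\phi_m$ converges strongly in $L^3$, so the pressure term converges. The forcing term converges by weak convergence in $L^2(0,T;H^1)$. The left side of \eqref{LEN} is weakly lower semicontinuous because $\phi_m\ge0$. This proves the inequality in \eqref{LEI} for $\phi_m$.

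Finally, $\phi_m\to\phi$ uniformly, together with all derivatives. The functions $|u|^2$, $|u|^3$, $pu$ and $|\nabla u|^2$ are integrable on $(0,T)\times\Omega$, and $\phi_mu\to\phi u$ in $L^2(0,T;H^1)$. Letting $m\to\infty$ gives \eqref{LEI}.
\end{proof}

Theorem \ref{stab} and Lemma \ref{limit} show that every Galerkin limit is suitable under (A1) and (A2). The estimate \eqref{rate} follows from \eqref{stabest} and \eqref{super2}. This proves Theorem \ref{main}.

\subsubsection{Step 3: truncations with flat faces}
If $\K$ has a flat face, the kernels $K_R$ do not decay in the direction normal to it, and Lemma \ref{kernel} gives no gain. We use the time variable instead.

\begin{lemma}\label{atoms}
Let (A1) hold and let $\mu_N\to\mu$ weakly. For every $m\ge1$ and $0<\gamma\le1/8$,
\[
\limsup_{N\to\infty}\delta_N(m)\le Cm\Big(\gamma^2+\gamma^{-4}\sum_{t\in[0,T]}\mu(\{t\})^2\Big).
\]
\end{lemma}
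\begin{proof}
Let $A=\{N-m<\rho\le N\}$, and write $u_N=v+w$ with $v=\Pi_{\gamma N}u_N$. The product $v\otimes v$ has no spectrum in $A$. So on $A$ we have $\widehat Z=\widehat{Z[G_1]}+\widehat{Z[G_2]}$, where
\[
G_1=v\otimes w+w\otimes v,\qquad G_2=w\otimes w .
\]

For $\xi\in A$, the convolution formula and the Cauchy--Schwarz inequality give
\[
|\widehat G_1(\xi)|^2\le C\|u_N\|^2\int_{\rho(\xi-\xi')\le\gamma N}|\widehat u_N(\xi')|^2\,d\lambda(\xi').
\]
Only frequencies with $\rho(\xi')\ge N/2$ occur in this integral. For fixed $\xi'$, the set $\{\xi\in A:\rho(\xi-\xi')\le\gamma N\}$ lies in a cone of aperture $C\gamma$. As in \eqref{count}, its $\lambda$-measure is at most $Cm\gamma^2N^2$ for large $N$. Hence
\[
\int_A|\widehat G_1|^2\,d\lambda\le Cm\gamma^2N^2\|u_N\|^2\int_{\rho\ge N/2}|\widehat u_N|^2\,d\lambda\le Cm\gamma^2\|\nabla u_N\|^2 .
\]
By \eqref{quad}, \eqref{Mbound}, Young's inequality and \eqref{energy},
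\begin{equation}\label{Z1}
\int_0^\infty\!\!\int_A|\xi|^2|\widehat{Z[G_1]}|^2\,d\lambda\,dt\le C\int_0^T\!\!\int_A|\widehat G_1|^2\,d\lambda\,dt\le Cm\gamma^2 .
\end{equation}

For the second source, $|\widehat G_2|\le C\|w\|^2\le C(\gamma N)^{-2}\|\nabla u_N\|^2$. Thus \eqref{quad}, \eqref{Mbound} and \eqref{count} give
\begin{equation}\label{Z2}
\int_0^\infty\!\!\int_A|\xi|^2|\widehat{Z[G_2]}|^2\,d\lambda\,dt\le Cm\gamma^{-4}\iint e^{-cN^2|s-s'|}\,d\mu_N(s)\,d\mu_N(s').
\end{equation}
For every $H>0$, the upper limit of the last double integral is at most $\iint e^{-H|s-s'|}d\mu\,d\mu$. As $H\to\infty$, this tends to $\sum_t\mu(\{t\})^2$. Combining \eqref{Z1} and \eqref{Z2} with \eqref{split} and \eqref{tail} proves the lemma.
\end{proof}

If $\mu$ has no atoms, we let $\gamma\to0$ in Lemma \ref{atoms} and obtain $\delta_N(m)\to0$ for every $m$. Lemma \ref{limit} then proves Theorem \ref{flat}.

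\section{Conclusion}
The weighted energy argument used for finite elements in \cite{CSZ,G06} needs a small remainder only for the discrete solution, and not for the whole discrete space. For the Fourier--Galerkin method we derived this smallness from the equation. As a result, the method yields suitable weak solutions without any added regularization, for spherical truncation and for every other symmetric convex truncation without flat faces.

Two cases are not settled here. For truncation to a cube, we have not excluded a failure of the local energy inequality when the limiting dissipation measure has an atom. We also have not treated Stokes eigenfunctions in a bounded domain with the no-slip condition, where an analogue of Lemma \ref{kernel} would be needed up to the boundary.

\end{document}
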